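\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\mathrm{d}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Sec}{sec}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Short closed geodesics under lower Ricci bounds]{Short closed geodesics and flexibility of minimal submanifolds under lower Ricci bounds}
\author{Claude}
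\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Cheeger's lower bound for the length of closed geodesics does not extend to lower Ricci curvature bounds in dimension three, the case not covered by Anderson's counterexamples of 1990. It fails even at almost maximal volume: for every $n\ge3$ there are metrics on $\Sph^n$ with $\Ric>n-1$, arbitrarily close to the round one in $C^0$, with arbitrarily short and strictly stable closed geodesics.

This follows from a sharp dichotomy for $m$-dimensional submanifolds under a lower bound on the $k$-th intermediate Ricci curvature. If $k\le m$, minimality is preserved by uniform convergence of the metrics. If $k>m$, every closed embedded submanifold can be made totally geodesic by a uniformly small change of the metric that keeps a given strict curvature bound. For the Ricci curvature, the second alternative covers all submanifolds of codimension at least two.
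\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Closed geodesics and lower curvature bounds}

A basic lemma of Cheeger \cite{Cheeger} bounds from below the length of every closed geodesic of a closed Riemannian $n$-manifold in terms of $n$, a lower bound on the sectional curvature, a lower bound on the volume and an upper bound on the diameter. It is the key estimate in his finiteness theorem. Heintze and Karcher \cite{HK} extended it to the volume of closed minimal submanifolds of any dimension. For hypersurfaces, their argument needs only a lower bound on the Ricci curvature.

Whether the Ricci curvature suffices in Cheeger's lemma depends on the dimension. For $n=2$ the two curvatures coincide. For $n\ge4$ Anderson \cite{Anderson} gave counterexamples, in which the short geodesics lie in rescaled gravitational instantons. They are thus carried by topology that concentrates at small scales. This mechanism is unavailable in dimension three, where noncollapsed manifolds with a lower Ricci bound are uniformly locally contractible \cite{Zhu} and can be smoothed in a controlled way by the Ricci flow \cite{ST}. It is also unavailable, in every dimension, when the volume is almost maximal \cite{Perelman,CC}. As far as we know, the validity of Cheeger's lemma under a lower Ricci bound has remained open in both situations.

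In this paper we show that the lemma fails in both. We also determine exactly which intermediate curvature bounds constrain minimal submanifolds of a given dimension under uniform convergence of the metrics.

\subsection*{Main results}

Let $(M^n,g)$ be a Riemannian manifold and let $1\le k\le n-1$. We denote by $\Ric_k(g)$ the continuous function
\begin{equation}\label{eq:Rick}
\Ric_k(g)(x):=\min\Big\{\sum_{i=1}^k\Sec_g(v,e_i)\ :\ v,e_1,\dots,e_k\in T_xM\text{ orthonormal}\Big\}.
\end{equation}
Lower bounds on $\Ric_1$ and on $\Ric_{n-1}$ are lower bounds on the sectional and on the Ricci curvature, respectively. We write $g_0$ for the round metric of curvature $1$ on $\Sph^n$. A closed minimal submanifold is \emph{strictly stable} if the second variation of its volume is positive on every nonzero normal field.

\begin{theorem}[cf.\ Theorem~\ref{thm:spheres}]\label{thm:introA}
Let $n\ge3$ and $0<\eta<1$. There is a smooth metric $g$ on $\Sph^n$ with
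\[
\Ric_g>(n-1)g,\qquad (1-\eta)g_0\le g\le g_0,
\]
which has a strictly stable simple closed geodesic of length less than $\eta$.

If stability is not required, then $g$ can be chosen conformal to $g_0$ and with $\Ric_2(g)>2$.
\end{theorem}

These metrics have diameter at most $\pi$ and volume at least $(1-\eta)^{n/2}\vol(\Sph^n,g_0)$. Hence in Cheeger's lemma the lower bound on $\Ric_1$ cannot be replaced by a lower bound on $\Ric_k$, for any $n\ge3$ and any $2\le k\le n-1$.

The geodesic in Theorem~\ref{thm:introA} is an ordinary small circle, chosen in advance. Its shape is not important, as the first half of the next statement shows. We say that $g_i\to g$ \emph{uniformly} if $\sup_M|g_i-g|_g\to0$.

\begin{theorem}[cf.\ Corollary~\ref{cor:geodesic} and Theorem~\ref{thm:rigid}]\label{thm:introB}
Let $(M^n,g)$ be a complete Riemannian manifold, let $1\le m,k\le n-1$ and $K\in\R$, and let $\Sigma^m\subset M$ be a closed embedded submanifold.
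\begin{enumerate}
\item Assume that $k>m$ and $\Ric_k(g)>K$. Then there are smooth metrics $g_i$ converging uniformly to $g$ such that $\Ric_k(g_i)>K$ and $\Sigma$ is totally geodesic for every $g_i$.
\item Assume that $k\le m$. If smooth metrics $g_i$ converge uniformly to $g$, if $\Ric_k(g_i)\ge K$, and if $\Sigma$ is minimal for every $g_i$, then $\Sigma$ is minimal for $g$.
\end{enumerate}
\end{theorem}

For instance, every smooth knot or link in a three-manifold of positive Ricci curvature becomes geodesic after a uniformly small change of the metric that keeps the Ricci curvature positive.

\subsection*{Consequences and strategies of the proofs}

Item (1) is a special case of Theorem~\ref{thm:jet}, according to which, for $k>m$, the normal derivatives of the metric along $\Sigma$ can be prescribed arbitrarily. Besides Theorem~\ref{thm:introA}, we derive from it the following results.
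\begin{itemize}
\item Two metrics with $\Ric_k>K$ that agree at the points of $\Sigma$ can be glued near $\Sigma$, with no condition on their first derivatives; see Corollary~\ref{cor:gluing}.
\item For each $1\le m\le n-2$, almost round spheres with $\Ric>n-1$ can contain arbitrarily small, strictly stable, totally geodesic $m$-spheres; see Theorem~\ref{thm:spheres}. The round sphere itself contains no stable closed minimal submanifold \cite{LS}.
\item The Michael--Simon inequality for $m$-dimensional submanifolds, $2\le m\le n-2$, fails with every constant under $\Ric_{m+1}>0$, even if the asymptotic volume ratio is close to $1$; see Corollary~\ref{cor:open}.
\item In dimension at least three, limits of unit speed geodesics along noncollapsing sequences with a lower Ricci bound can be arbitrary $1$-Lipschitz curves, even when the limit space is smooth; see Corollary~\ref{cor:curves}.
\end{itemize}

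Both halves of Theorem~\ref{thm:introB} come from the Hessian of the distance function $d$ from $\Sigma$. At leading order it has the eigenvalue $0$ in the $m$ directions tangent to $\Sigma$ and in the radial direction. In the remaining $n-m-1$ directions it has the eigenvalue $1/d$.

For item (1), we first change the metric by hand in a tube of radius $\eps$ around $\Sigma$. This creates curvature of size $1/\eps$ and of no definite sign. We then apply a conformal factor $e^{-2w}$, where $w$ is a smoothing of a multiple of $\eps^\delta d^{1-\delta}$. Up to a positive factor, the Hessian of $d^{1-\delta}$ has approximately the eigenvalues
\[
-\delta,\qquad\underbrace{0,\dots,0}_{m},\qquad\underbrace{1,\dots,1}_{n-m-1}.
\]
Its effect on $\Ric_k$ is governed by the $k+1$ smallest of them. These include a $1$ exactly when $k>m$, and in that case the effect is positive if $\delta$ is small. The gain has size $\eps^\delta d^{-1-\delta}$. It is thus of order $1/\eps$ in the thin tube, where it repairs the first modification. At a fixed distance from $\Sigma$ the function $w$ tends to zero in $C^2$, so it can be cut off there.

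For item (2), we express the bound on the mean curvature of $\Sigma$ as an upper bound on $\Delta d$ in the sense of distributions. Such a bound passes to uniform limits of the metrics.

\subsection*{Comparison with the previous literature}

\begin{itemize}
\item Gluing lemmas for Ricci curvature bounds along a submanifold go back to Gao and Yau \cite{GY} and to Wraith \cite{Wraith}. They are instances of Gromov's local flexibility lemma, proved by B\"ar and Hanke \cite{BH}. These results require the two metrics to have the same $1$-jet along the submanifold, so they cannot change its second fundamental form. We remove this requirement when $k>m$. We use \cite{BH} only in Corollary~\ref{cor:gluing}, and through it in the statements on strict stability.
\item Local conformal changes by functions of a distance were used to improve the Ricci curvature by Ehrlich \cite{Ehrlich}. Powers of the distance are standard singular barriers for conditions on the eigenvalues of the Hessian, see for instance \cite{HL}. Here such a barrier is used to absorb a change of the $1$-jet.
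\item Chahine \cite{Chahine} extended the Heintze--Karcher estimates to lower bounds on $\Ric_k$ with $k=\min\{m,n-m-1\}$. Brendle's Michael--Simon inequality under nonnegative sectional curvature \cite{Brendle} was extended to intermediate Ricci curvature by Ma and Wu \cite{MW}, and recently to $\Ric_{m-1}\ge0$ by Kwong, Lee and Ricci \cite{KLR}. Corollary~\ref{cor:open} shows that neither a lower volume bound for closed minimal submanifolds nor a Michael--Simon inequality can hold once $k\ge m+1$.
\item Petersen, Shteingold and Wei \cite{PSW} proved Cheeger's lemma when the sectional curvature is almost bounded below in $L^p$, for $p>n-1$. Our conformal examples show that this fails for every $p<n-1$, even in the presence of a pointwise lower Ricci bound; see Remark~\ref{rem:Lp}.
\item Item (2) of Theorem~\ref{thm:introB} is included to show that item (1) is sharp, and its proof is a variation on known arguments. The comparison estimate is of the kind found in \cite{HK,Chahine,KLR}. For hypersurfaces, Laplacian bounds for the distance function are used as a stable notion of mean curvature bound in \cite{Ketterer,APPS}.
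\end{itemize}

\section{Preliminaries}

Manifolds and metrics are smooth, and ambient manifolds are connected and complete. A closed submanifold is compact and has no boundary. Norms and covariant derivatives refer to $g$ unless otherwise specified.

\subsection{Intermediate Ricci curvature and conformal changes}

Averaging over the subsets of $\{e_1,\dots,e_\ell\}$ with $k$ elements gives
\begin{equation}\label{eq:average}
\frac1\ell\Ric_\ell(g)\ge\frac1k\Ric_k(g)\qquad\text{for }1\le k\le\ell\le n-1.
\end{equation}
For a symmetric bilinear form $B$ on $(T_xM,g)$ we set
\[
Q_k^g(B):=\min\Big\{kB(v,v)+\sum_{i=1}^kB(e_i,e_i)\ :\ v,e_1,\dots,e_k\text{ $g$-orthonormal}\Big\}.
\]
This quantity is positively homogeneous and nondecreasing in $B$. The expression being minimized is $(k-1)B(v,v)$ plus the trace of $B$ on a subspace of dimension $k+1$. Hence, if $\beta_1\le\dots\le\beta_n$ are the eigenvalues of $B$, then
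\begin{equation}\label{eq:Qeigen}
Q_k^g(B)=k\beta_1+\beta_2+\dots+\beta_{k+1}.
\end{equation}

If $w$ is a smooth function and $v,e$ are $g$-orthonormal, then by \cite[Theorem 1.159]{Besse}
\begin{equation}\label{eq:confsec}
\Sec_{e^{-2w}g}(v,e)=e^{2w}\Big(\Sec_g(v,e)+\nabla^2w(v,v)+\nabla^2w(e,e)+\di w(v)^2+\di w(e)^2-|\di w|^2\Big).
\end{equation}
Summing over $e=e_1,\dots,e_k$ and discarding the nonnegative squares, we get
\begin{equation}\label{eq:conf}
\Ric_k(e^{-2w}g)\ge e^{2w}\Big(\Ric_k(g)+Q_k^g(\nabla^2w)-k|\di w|^2\Big).
\end{equation}

\subsection{Submanifolds and tubular neighbourhoods}

Let $\Sigma^m\subset M^n$ be a closed embedded submanifold, with $1\le m\le n-1$. Its second fundamental form is $\II(X,Y)=(\nabla_XY)^\perp$, and its mean curvature vector is $H=\operatorname{tr}\II$. We put
\[
d:=\dist(\cdot,\Sigma),\qquad f:=d^2/2.
\]
We shall use the following standard facts, see \cite{Gray}. In a tubular neighbourhood of $\Sigma$ the function $f$ is smooth, and $|\di f|=d$. At points of $\Sigma$, the Hessian $\nabla^2f$ is the orthogonal projection onto the normal space. At the other points of the tube, $d$ is smooth, $|\nabla^2d|\le C/d$, and $\nabla d$ is an eigenvector of $\nabla^2f$ with eigenvalue $1$. Finally, for every unit normal vector $\nu$ at $p\in\Sigma$,
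\begin{equation}\label{eq:expansion}
\Delta d\big(\exp_p(t\nu)\big)=\frac{n-m-1}{t}-\langle H(p),\nu\rangle+O(t)\qquad\text{as }t\downarrow0.
\end{equation}

Let $h$ be a symmetric $2$-tensor near $\Sigma$ that \emph{vanishes along $\Sigma$}, by which we mean that $h_p=0$ on the whole of $T_pM$ for every $p\in\Sigma$. Then $\nabla_Xh=0$ for $X$ tangent to $\Sigma$, and $g$ and $g+h$ have the same normal spaces along $\Sigma$. The Koszul formula therefore gives
\begin{equation}\label{eq:IIchange}
\langle\II_{g+h}(X,Y),\nu\rangle=\langle\II_g(X,Y),\nu\rangle-\tfrac12(\nabla_\nu h)(X,Y)
\end{equation}
for all $X,Y$ tangent and $\nu$ normal to $\Sigma$.

\subsection{Local flexibility}

We shall use the following special case of \cite[Theorem 1.2]{BH}.

\begin{theorem}[B\"ar--Hanke]\label{thm:BH}
Let $\mathcal R$ be an open set of $2$-jets of Riemannian metrics on $M$, and let $\hat g$ be a metric on $M$ whose $2$-jet lies in $\mathcal R$ at every point. Let $V$ be an open neighbourhood of a closed set $\Sigma\subset M$. Let $(\hat g_t)_{t\in[0,1]}$ be a smooth path of metrics on $V$, with $\hat g_0=\hat g|_V$, whose $2$-jets lie in $\mathcal R$ and whose $1$-jets at the points of $\Sigma$ do not depend on $t$.

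Then there is a smooth metric on $M$, with $2$-jet in $\mathcal R$ at every point, that equals $\hat g_1$ near $\Sigma$ and equals $\hat g$ outside $V$.
\end{theorem}

\section{The distance function from a submanifold}

In this section we establish the two properties of $d$ that lie behind Theorem~\ref{thm:introB}.

\subsection{Laplacian comparison for \texorpdfstring{$k\le m$}{k at most m}}

\begin{proposition}\label{prop:laplace}
Let $\Sigma^m\subset(M^n,g)$ be a closed embedded submanifold with $|H|\le\Lambda$. Assume that $\Ric_k(g)\ge-k\kappa$ for some $\kappa\ge0$ and some $1\le k\le m$. Then
\begin{equation}\label{eq:laplace}
\Delta d\le\frac{n-m-1}{d}+\Lambda+(n-1)\kappa\,d
\end{equation}
in the sense of distributions on $M\setminus\Sigma$.
\end{proposition}

\begin{proof}
The function $d$ is locally semiconcave on $M\setminus\Sigma$, see \cite{MM}. Hence the singular part of its distributional Laplacian is nonpositive, and $d$ has a second order Taylor expansion almost everywhere. It suffices to prove \eqref{eq:laplace} at a point $q$ where such an expansion exists.

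Let $t=d(q)$, and let $\sigma:[0,t]\to M$ be a unit speed minimizing geodesic from a point $p\in\Sigma$ to $q$. Since $d(\sigma(s))=s$, we have $\nabla^2d(\sigma',\sigma')=0$ at $q$. Choose a parallel orthonormal frame $E_1,\dots,E_{n-1}$ of $(\sigma')^\perp$ such that $E_1(0),\dots,E_m(0)$ span $T_p\Sigma$, and write $K_a(s):=\Sec(\sigma'(s),E_a(s))$. We apply the second variation formula for the length, with the initial point moving in $\Sigma$, to the fields $E_a$ for $a\le m$ and to the fields $(s/t)E_a$ for $a>m$. At $q$ this gives
\begin{align*}
\nabla^2d(E_a,E_a)&\le-\big\langle\II(E_a(0),E_a(0)),\sigma'(0)\big\rangle-\int_0^tK_a\,\di s&&\text{for }a\le m,\\
\nabla^2d(E_a,E_a)&\le\frac1t-\int_0^t\frac{s^2}{t^2}K_a\,\di s&&\text{for }a>m.
\end{align*}
Summing and regrouping the curvature terms, we obtain
\[
\Delta d(q)\le\frac{n-m-1}{t}+\Lambda-\int_0^t\bigg[\Big(1-\frac{s^2}{t^2}\Big)\sum_{a=1}^mK_a+\frac{s^2}{t^2}\sum_{a=1}^{n-1}K_a\bigg]\di s.
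\]
As $k\le m$, both sums are at least $-(n-1)\kappa$ by \eqref{eq:average}.
\end{proof}

The next statement contains item (2) of Theorem~\ref{thm:introB}.

\begin{theorem}\label{thm:rigid}
Let $1\le k\le m\le n-1$, and let $g_i\to g$ uniformly on $M^n$, with $\Ric_k(g_i)\ge K$. Let $\Sigma_i$ and $\Sigma$ be closed embedded $m$-dimensional submanifolds with $\Sigma_i\to\Sigma$ in the Hausdorff distance. If $|H_{\Sigma_i}|\le\Lambda$ with respect to $g_i$ for every $i$, then $|H_\Sigma|\le\Lambda$ with respect to $g$.
\end{theorem}

\begin{proof}
Let $d_i$ be the $g_i$-distance from $\Sigma_i$, and let $\kappa:=|K|/k$. The functions $d_i$ are uniformly Lipschitz and converge to $d$ locally uniformly. Hence their differentials converge weakly-$*$ in $L^\infty_{\rm loc}$.

Let $\varphi\ge0$ be smooth and compactly supported in $M\setminus\Sigma$. For large $i$ its support is disjoint from $\Sigma_i$, and Proposition~\ref{prop:laplace} gives
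\[
-\int g_i(\nabla^{g_i}d_i,\nabla^{g_i}\varphi)\,\di\!\vol_{g_i}\le\int\varphi\Big(\frac{n-m-1}{d_i}+\Lambda+(n-1)\kappa\,d_i\Big)\di\!\vol_{g_i}.
\]
No derivative of $g_i$ appears here, so we can pass to the limit. Thus $d$ satisfies \eqref{eq:laplace} on $M\setminus\Sigma$, and it does so pointwise where it is smooth. Comparing with \eqref{eq:expansion} and letting $t\downarrow0$, we find $-\langle H_\Sigma,\nu\rangle\le\Lambda$ for every unit normal vector $\nu$.
\end{proof}

\subsection{A barrier for \texorpdfstring{$k>m$}{k greater than m}}

Assume now that $1\le m<k\le n-1$. For $\eps>0$ we define, in a tubular neighbourhood of $\Sigma$, the smooth functions
\begin{equation}\label{eq:barrier}
\rho:=\sqrt{d^2+\eps^2},\qquad u_\eps:=\frac{\eps^\delta}{1-\delta}\big(\rho^{1-\delta}-\eps^{1-\delta}\big),\qquad\lambda_\eps:=\eps^\delta\rho^{-1-\delta},\qquad\text{where }\delta:=\frac1{2k}.
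\end{equation}
Since $\rho^2=2f+\eps^2$, differentiation gives
\begin{equation}\label{eq:derivatives}
\di u_\eps=\lambda_\eps\,\di f,\qquad\nabla^2u_\eps=\lambda_\eps B_\eps,\qquad B_\eps:=\nabla^2f-(1+\delta)\frac{\di f\otimes\di f}{\rho^2}.
\end{equation}
In particular, $u_\eps$ and $\di u_\eps$ vanish along $\Sigma$. From $\max\{d,\eps\}\le\rho\le d+\eps$ we get
\begin{equation}\label{eq:elementary}
0\le u_\eps\le2\eps^\delta d^{1-\delta},\qquad\lambda_\eps d\le1,\qquad\lambda_\eps d^2\le\eps^\delta d^{1-\delta}.
\end{equation}
Where $d\le\eps$ we have $\rho\le\sqrt2\,\eps$, and therefore
\begin{equation}\label{eq:core}
\lambda_\eps\ge\frac1{2\eps}\qquad\text{on }\{d\le\eps\}.
\end{equation}

\begin{lemma}\label{lem:barrier}
There is $r_0>0$ such that, for every $\eps>0$, on $\{d\le r_0\}$ the form $B_\eps$ has operator norm at most $3$ and satisfies
\[
Q_k^g(B_\eps)\ge\frac38.
\]
\end{lemma}

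\begin{proof}
Along $\Sigma$, the eigenvalues of $\nabla^2f$ are $0$, with multiplicity $m$, and $1$, with multiplicity $n-m$. By compactness we can choose $r_0$ so that on $\{d\le r_0\}$ the ordered eigenvalues of $\nabla^2f$ differ from these by at most $1/(8k)$. As $|\di f|\le\rho$, the bound on the norm of $B_\eps$ follows.

Fix a point with $0<d\le r_0$. There we have
\[
B_\eps\ge B_0:=\nabla^2f-(1+\delta)\frac{\di f\otimes\di f}{d^2}.
\]
The unit vector $\nabla f/d=\nabla d$ is an eigenvector of $\nabla^2f$ with eigenvalue $1$. Hence the spectrum of $B_0$ is that of $\nabla^2f$, with one eigenvalue $1$ replaced by $-\delta$. In increasing order it consists of $-\delta$, then $m$ numbers not smaller than $-1/(8k)$, and then $n-m-1$ numbers not smaller than $1-1/(8k)$. Since $1\le k-m\le n-m-1$, formula \eqref{eq:Qeigen} gives
\[
Q_k^g(B_\eps)\ge Q_k^g(B_0)\ge-k\delta-\frac m{8k}+(k-m)\Big(1-\frac1{8k}\Big)=k-m-\frac58\ge\frac38.
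\]
The inequality extends to the points of $\Sigma$ by continuity.
\end{proof}

\section{Prescribing the first jet of the metric and consequences}

\subsection{The deformation theorem}

No curvature assumption is made on $g+h$ in the following statement.

\begin{theorem}\label{thm:jet}
Let $1\le m<k\le n-1$, and let $(M^n,g)$ satisfy $\Ric_k(g)>K$. Let $\Sigma^m\subset M$ be a closed embedded submanifold and let $U$ be a neighbourhood of $\Sigma$. Let $h$ be a smooth symmetric $2$-tensor, defined near $\Sigma$ and vanishing along $\Sigma$. Then for all sufficiently small $\eps>0$ there are smooth metrics $g_\eps$ on $M$ such that:
\begin{enumerate}
\item[(i)] $g_\eps=g$ outside a fixed compact subset of $U$;
\item[(ii)] $g_\eps$ and $g+h$ have the same $1$-jet at every point of $\Sigma$;
\item[(iii)] $\Ric_k(g_\eps)>K$ on $M$;
\item[(iv)] $g_\eps\to g$ smoothly on compact subsets of $M\setminus\Sigma$, and, with $C$ independent of $\eps$,
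\[
|g_\eps-g|\le C\eps^{1/(2k)},\qquad|\nabla(g_\eps-g)|\le C,\qquad|\nabla^2(g_\eps-g)|\le C/d.
\]
\end{enumerate}
If $h$ is a function times $g$, then $g_\eps$ is conformal to $g$.
\end{theorem}

\begin{proof}
Let $r_0\le1$ be as in Lemma~\ref{lem:barrier}. Decreasing it, we can assume that $\{d\le2r_0\}$ lies in $U$, in the domain of $h$ and in a tubular neighbourhood of $\Sigma$. By compactness there is $K'>K$ such that $\Ric_k(g)\ge K'$ on $\{d\le2r_0\}$. Fix a smooth function $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,1/2]$ and $\chi=0$ on $[1,\infty)$. We take $\eps<r_0$. All the constants below are independent of $\eps$.

\medskip
\textbf{Step 1.} We change the $1$-jet in a thin tube. Set
\[
\bar g:=g+\chi(d/\eps)\,h.
\]
Then $\bar g=g+h$ on $\{d\le\eps/2\}$ and $\bar g=g$ on $\{d\ge\eps\}$. We have $|h|\le Cd$ and $|\nabla h|+|\nabla^2h|\le C$. The first and second derivatives of $\chi(d/\eps)$ are bounded by $C/\eps$ and by $C/\eps^2$, respectively. Therefore
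\begin{equation}\label{eq:gbar}
|\bar g-g|\le C\eps,\qquad|\nabla(\bar g-g)|\le C,\qquad|\nabla^2(\bar g-g)|\le C/\eps.
\end{equation}
In particular, $\bar g$ is a metric for small $\eps$. The difference $S:=\bar\nabla-\nabla$ of the Levi-Civita connections of $\bar g$ and $g$ is supported in $\{d\le\eps\}$, and it satisfies $|S|\le C$ and $|\nabla S|\le C/\eps$. The two curvature tensors differ by terms that are linear in $\nabla S$ or quadratic in $S$. Thus there is $C_1>0$ such that
\begin{equation}\label{eq:loss}
\Ric_k(\bar g)\ge-\frac{C_1}\eps\qquad\text{on }\{d\le\eps\}.
\end{equation}

\medskip
\textbf{Step 2.} We introduce the conformal correction. Put $A:=8(C_1+1)$ and, with $u_\eps$ as in \eqref{eq:barrier}, define
\[
w:=A\,\chi\Big(\frac d{2r_0}\Big)u_\eps,\qquad g_\eps:=e^{-2w}\bar g,
\]
where $w$ is extended by zero outside $\{d\le2r_0\}$. Item (i) and the last assertion of the theorem are clear. Item (ii) holds because $w$ and $\di w$ vanish along $\Sigma$. Item (iv) follows from \eqref{eq:barrier}, \eqref{eq:derivatives}, \eqref{eq:elementary} and \eqref{eq:gbar}, since $1/\eps\le1/d$ on the support of $\bar g-g$.

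We claim that, for all small $\eps$,
\begin{equation}\label{eq:gain}
Q_k^{\bar g}(\bar\nabla^2w)-k|\di w|_{\bar g}^2\ge\frac A4\lambda_\eps\qquad\text{on }\{d\le r_0\}.
\end{equation}
On this set $w=Au_\eps$, so \eqref{eq:derivatives} gives
\[
\bar\nabla^2w=\nabla^2w-\di w\circ S=A\lambda_\eps\big(B_\eps-\di f\circ S\big).
\]
Here $|\di f\circ S|\le C\eps$, because $|\di f|=d\le\eps$ on the support of $S$. By \eqref{eq:gbar} and the Gram--Schmidt process, every $\bar g$-orthonormal frame is within $C\eps$ of a $g$-orthonormal one. Since $B_\eps$ is bounded, Lemma~\ref{lem:barrier} yields
\[
Q_k^{\bar g}(\bar\nabla^2w)\ge A\lambda_\eps\Big(\frac38-C\eps\Big).
\]
On the other hand, by \eqref{eq:elementary} and $d\le r_0\le1$,
\[
k|\di w|_{\bar g}^2\le2kA^2\lambda_\eps^2d^2\le A\lambda_\eps\cdot2kA\eps^\delta.
\]
Thus \eqref{eq:gain} holds as soon as $C\eps+2kA\eps^\delta\le1/8$.

\medskip
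\textbf{Step 3.} We prove item (iii). By \eqref{eq:conf}, applied to $\bar g$, and by \eqref{eq:gain},
\begin{equation}\label{eq:total}
\Ric_k(g_\eps)\ge e^{2w}\Big(\Ric_k(\bar g)+\frac A4\lambda_\eps\Big)\qquad\text{on }\{d\le r_0\}.
\end{equation}
Recall that $0\le w\le C\eps^\delta$. We consider three regions.

On $\{d\le\eps\}$, by \eqref{eq:core} and \eqref{eq:loss}, the right hand side of \eqref{eq:total} is at least
\[
e^{2w}\Big(-\frac{C_1}\eps+\frac A{8\eps}\Big)\ge\frac1\eps.
\]
This is larger than $K$ for small $\eps$.

On $\{\eps<d\le r_0\}$ we have $\bar g=g$. Hence the right hand side of \eqref{eq:total} is at least $e^{2w}K'$, which is larger than $K$ for small $\eps$ because $w\to0$ uniformly.

On $\{r_0\le d\le2r_0\}$ the metrics $g_\eps$ converge to $g$ in $C^2$, so again $\Ric_k(g_\eps)>K$ for small $\eps$.

Outside these three regions $g_\eps=g$, and the proof is complete.
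\end{proof}

We can now prove item (1) of Theorem~\ref{thm:introB}.

\begin{corollary}\label{cor:geodesic}
Let $M$, $g$, $\Sigma$, $U$ and $k$ be as in Theorem~\ref{thm:jet}.
\begin{enumerate}
\item There are metrics $g_\eps$ satisfying \textup{(i)}, \textup{(iii)} and \textup{(iv)} for which $\Sigma$ is totally geodesic.
\item There are metrics $g_\eps$ conformal to $g$ and satisfying \textup{(i)}, \textup{(iii)} and \textup{(iv)} for which $\Sigma$ is minimal. If $\Sigma$ is totally umbilical for $g$, in particular if $m=1$, then $\Sigma$ is totally geodesic for these metrics.
\end{enumerate}
In both cases $g_\eps-g$ vanishes along $\Sigma$.
\end{corollary}

\begin{proof}
Write the points near $\Sigma$ as $\exp_p(y)$, with $p\in\Sigma$ and $y$ normal to $\Sigma$ at $p$. For (1), let $h$ at $\exp_p(y)$ be the parallel transport, along $t\mapsto\exp_p(ty)$, of the form
\[
(X,Y)\mapsto2\langle\II_g(X^\top,Y^\top),y\rangle
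\]
on $T_pM$. Then $h$ is smooth and vanishes along $\Sigma$, and \eqref{eq:IIchange} gives $\II_{g+h}=0$. For (2), let $h:=\frac2m\langle H(p),y\rangle\,g$ at $\exp_p(y)$. Then \eqref{eq:IIchange} shows that $\II_{g+h}$ is the trace-free part of $\II_g$.

The second fundamental form depends only on the $1$-jet of the metric along $\Sigma$. Hence Theorem~\ref{thm:jet} gives the conclusion in both cases.
\end{proof}

Once the $1$-jets have been matched, the whole germ can be prescribed.

\begin{corollary}\label{cor:gluing}
Let $M$, $g$, $\Sigma$, $U$ and $k$ be as in Theorem~\ref{thm:jet}. Let $g'$ be a metric defined near $\Sigma$ such that $g'-g$ vanishes along $\Sigma$ and $\Ric_k(g')>K$ at the points of $\Sigma$. Then for every $\eta>0$ there is a metric $\tilde g$ on $M$ such that
\[
\Ric_k(\tilde g)>K,\qquad|\tilde g-g|<\eta,\qquad\tilde g=g'\text{ near }\Sigma,\qquad\tilde g=g\text{ outside }U.
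\]
\end{corollary}

\begin{proof}
Let $\mathcal R$ be the open set of $2$-jets of metrics $\tilde g$ with $\Ric_k(\tilde g)>K$ and $|\tilde g-g|<\eta$. Apply Theorem~\ref{thm:jet} with $h=g'-g$, and fix $\eps$ so small that the $2$-jet of $g_\eps$ lies in $\mathcal R$ everywhere.

The metrics $\hat g_t:=(1-t)g_\eps+tg'$ have the same $1$-jet along $\Sigma$. At each point of $\Sigma$ they therefore have the same orthonormal frames, and their curvature tensors depend affinely on $t$. So their $2$-jets lie in $\mathcal R$ along $\Sigma$. By compactness, the same holds for all $t\in[0,1]$ on a neighbourhood $V\Subset U$ of $\Sigma$. We conclude by Theorem~\ref{thm:BH}.
\end{proof}

\subsection{Short geodesics and small minimal spheres}

Theorem~\ref{thm:introA} is the case $m=1$ of the following result.

\begin{theorem}\label{thm:spheres}
Let $1\le m\le n-2$ and $0<\eta<1$. There are metrics $g_1$ and $g_2$ on $\Sph^n$, with $(1-\eta)g_0\le g_j\le g_0$, and an embedded $m$-sphere $\Sigma\subset\Sph^n$, which for both metrics is totally geodesic and has volume less than $\eta$, such that:
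\begin{enumerate}
\item $g_1$ is conformal to $g_0$ and $\Ric_{m+1}(g_1)>m+1$, so that $\Ric_{g_1}>(n-1)g_1$;
\item $\Ric_{g_2}>(n-1)g_2$ and $\Sigma$ is strictly stable for $g_2$.
\end{enumerate}
\end{theorem}

\begin{proof}
The metric $g:=(1-\eta/2)g_0$ satisfies $\Ric_k(g)>k$ for all $k$. Every metric that is uniformly close enough to $g$ lies between $(1-\eta)g_0$ and $g_0$. Let $\Sigma$ be a small round $m$-sphere in $(\Sph^n,g)$, with induced metric $g_\Sigma$ of radius $r$. We take $r$ so small that $\vol(\Sigma)<\eta$ and $r^{-2}>4n$.

Since $\Sigma$ is totally umbilical, item (1) follows from item (2) of Corollary~\ref{cor:geodesic}, with $k=K=m+1$, and from \eqref{eq:average}.

For item (2) we use Corollary~\ref{cor:gluing} with $k=K=n-1$. It suffices to find a metric $g'$ near $\Sigma$ which along $\Sigma$ agrees with $g$ and has Ricci curvature larger than $n-1$, and for which $\Sigma$ is totally geodesic and strictly stable.

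The normal bundle of $\Sigma$ is trivial. By means of an orthonormal framing and of the normal exponential map, we identify a neighbourhood of $\Sigma$ with $\Sigma\times D$, where $D\subset\R^{n-m}$ is a small ball with coordinate $y$. Then $g=g_\Sigma+|\di y|^2$ along $\Sigma=\{y=0\}$. Let $g_D$ be the metric of constant curvature $2n$ on $D$, written in normal coordinates. Consider the warped product
\[
g_\phi:=\phi(y)^2g_\Sigma+g_D,\qquad\phi(y):=1+\tfrac12P(y,y),
\]
where $P$ is a symmetric bilinear form to be chosen. This metric agrees with $g$ along $\Sigma$, and $\Sigma$ is totally geodesic for it. Let $X$ be a unit vector tangent to $\Sigma$ and let $Y$ be a unit normal vector. The formulas for warped products \cite[Proposition 9.106]{Besse} give $\Ric(X,Y)=0$ and
\begin{equation}\label{eq:warped}
\Ric(X,X)=\frac{m-1}{r^2}-\operatorname{tr}P,\qquad\Ric(Y,Y)=2n(n-m-1)-mP(Y,Y).
\end{equation}
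The second variation of the volume in the direction of a normal field $Z:\Sigma\to\R^{n-m}$ is
\begin{equation}\label{eq:index}
\int_\Sigma\big(|\nabla Z|^2+mP(Z,Z)\big).
\end{equation}

\medskip
\textbf{Case 1: $m\ge2$.} Take $P(y,y)=|y|^2$ and $g':=g_\phi$. The quantities in \eqref{eq:warped} are at least $4n-(n-m)$ and $2n-m$, respectively, so they exceed $n-1$. The form \eqref{eq:index} is positive definite.

\medskip
\textbf{Case 2: $m=1$.} Now $\Sigma=\R/L\mathbb Z$, with $L=2\pi r$ and arc length parameter $s$. Positive Ricci curvature forces $P$ to have a negative direction, so we obtain stability by twisting the normal bundle. As $n-1\ge2$, we can write $y=(y',y'')\in\mathbb C\times\R^{n-3}$. Take
\[
P(y,y):=-n|y'|^2+|y''|^2.
\]
By \eqref{eq:warped} we have $\Ric(X,X)=n+3$ and $\Ric(Y,Y)\ge2n-1$, and both exceed $n-1$.

Lift $g_\phi$ to $\R\times D$ and set
\[
g':=\Phi^*g_\phi,\qquad\Phi(s,y',y''):=\big(s,e^{i\pi s/L}y',y''\big).
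\]
Translations in $s$ and rotations of $y'$ are isometries of $g_\phi$. Hence $g'$ is invariant under translations in $s$, and it descends to $\Sigma\times D$. Along $\{y=0\}$ the differential of $\Phi$ preserves $\di s^2+|\di y|^2$, so $g'$ agrees with $g$ along $\Sigma$. Since $\Phi$ is a local isometry fixing the axis, $\Sigma$ is a geodesic of $g'$, and along it the Ricci curvature of $g'$ exceeds $n-1$.

A normal field along $\Sigma$ corresponds under $\Phi$ to a field $Z=(Z_1,Z_2)$ with $Z_1(s+L)=-Z_1(s)$ and $Z_2(s+L)=Z_2(s)$. The frequencies in the Fourier expansion of $Z_1$ are odd multiples of $\pi/L=1/(2r)$. Thus the second variation of the length is
\[
\int_0^L\big(|\dot Z_1|^2-n|Z_1|^2+|\dot Z_2|^2+|Z_2|^2\big)\di s\ge\int_0^L\Big(\Big(\frac1{4r^2}-n\Big)|Z_1|^2+|Z_2|^2\Big)\di s.
\]
This is positive for $Z\not\equiv0$, by the choice of $r$.
\end{proof}

\begin{remark}\label{rem:Lp}
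The function $d^{-p}$ is locally integrable when $p<n-m$. By item (iv) of Theorem~\ref{thm:jet} and dominated convergence, $g_\eps\to g$ in $W^{2,p}$ for $1\le p<n-m$, and the curvature tensors converge in $L^p$. In particular, given $1\le p<n-1$, the conformal metrics in Theorem~\ref{thm:introA} can be chosen so that $\int_{\Sph^n}(1-\Ric_1(g))_+^p$ is arbitrarily small.
\end{remark}

\subsection{Further consequences}

The asymptotic volume ratio of a complete $n$-manifold with nonnegative Ricci curvature is $\lim_{R\to\infty}\vol(B_R(x))/(\omega_nR^n)$, where $\omega_n$ is the volume of the Euclidean unit ball.

\begin{corollary}\label{cor:open}
Let $1\le m\le n-2$ and $0<\theta<1$. There is a complete, conformally flat metric on $\R^n$, with $\Ric_{m+1}>0$ and asymptotic volume ratio $\theta$, that contains embedded totally geodesic $m$-spheres $\Sigma_j$ with $\vol(\Sigma_j)\to0$.

In particular, if $m\ge2$, there is no constant $C$ such that
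\begin{equation}\label{eq:MS}
\Big(\int_\Sigma|\varphi|^{\frac m{m-1}}\Big)^{\frac{m-1}m}\le C\int_\Sigma\big(|\nabla\varphi|+|H||\varphi|+|\varphi|\big)
\end{equation}
holds for all closed $m$-dimensional submanifolds $\Sigma$ of this manifold and all $\varphi\in C^\infty(\Sigma)$.
\end{corollary}

\begin{proof}
Define $a\in(0,1)$ by $(1-a)^{n-1}=\theta$, and let $g:=(1+|x|^2)^{-a}|\di x|^2$. This metric is complete. It is asymptotic to the cone over the round sphere of radius $1-a$, so its asymptotic volume ratio is $\theta$. By \eqref{eq:confsec}, its radial and tangential sectional curvatures are
\[
2a(1+|x|^2)^{a-2}\qquad\text{and}\qquad a\big(2+(2-a)|x|^2\big)(1+|x|^2)^{a-2}.
\]
Hence all its sectional curvatures are positive.

Choose disjoint Euclidean unit balls $U_j$ going to infinity, and Euclidean round $m$-spheres $\Sigma_j\subset U_j$ whose $g$-volumes tend to $0$. These spheres are totally umbilical for $g$, since umbilicity is conformally invariant. In each $U_j$ we apply item (2) of Corollary~\ref{cor:geodesic}, with $k=m+1$ and $K=0$, changing the metric by at most $2^{-j}$ in the uniform norm. The resulting metric is smooth, complete and conformally flat, and it satisfies $\Ric_{m+1}>0$. Its ratio to $g$ tends to $1$ at infinity, so the asymptotic volume ratio is still $\theta$.

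Finally, \eqref{eq:MS} with $\Sigma=\Sigma_j$ and $\varphi=1$ would give $\vol(\Sigma_j)\ge C^{-m}$ for all $j$.
\end{proof}

Under a lower bound on the sectional curvature and in the absence of collapse, limits of geodesics are quasigeodesics, and in a smooth manifold quasigeodesics are geodesics, see \cite{Petrunin}. Under the weaker bounds on $\Ric_k$, $k\ge2$, only the Lipschitz constant is retained.

\begin{corollary}\label{cor:curves}
Let $2\le k\le n-1$, let $(M^n,g)$ satisfy $\Ric_k(g)>K$, and let $c:[0,T]\to M$ be any $1$-Lipschitz curve. Then there are metrics $g_N$ with $\Ric_k(g_N)>K$ and unit speed $g_N$-geodesics $c_N:[0,T]\to M$ such that $g_N\to g$ and $c_N\to c$ uniformly.
\end{corollary}

\begin{proof}
Let $\tau:=T/N$. By slightly moving the points $c\big((1-\frac1N)j\tau\big)$, we find distinct points $x_0,\dots,x_N$ with
\[
\dist(x_j,x_{j+1})<\tau,\qquad\dist(x_j,c(j\tau))<2\tau.
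\]
Since $n\ge3$, by general position there is a smooth simple closed curve that passes through $x_0,\dots,x_N$ in this order, and whose arc from $x_j$ to $x_{j+1}$ is shorter than $\tau$ for each $j<N$. Inserting a thin spiral into each of these arcs, we make its length exactly $\tau$ and keep the curve embedded. Let $\Sigma$ be the resulting closed curve, and let $c_N$ be its parametrization by $g$-arc length with $c_N(j\tau)=x_j$. Then $\dist(c_N(t),c(t))\le4\tau$ for all $t\in[0,T]$.

By Corollary~\ref{cor:geodesic}, there is a metric $g_N$ with $\Ric_k(g_N)>K$ and $|g_N-g|\le1/N$ for which $\Sigma$ is a geodesic. As $g_N-g$ vanishes along $\Sigma$, the curve $c_N$ has unit speed for $g_N$ as well.
\end{proof}

\end{document}
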